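# Stability of Charged Black Holes against Infinitely Blueshifted Null Particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-extremal charged Reissner–Nordström black hole is nonlinearly asymptotically stable against small spherical clouds of collisionless charged null particles, although such particles can be infinitely blueshifted. The particle charge is arbitrary, and no lower bound is placed on energy or angular momentum. A repelled cloud decays exponentially. An attracted cloud decays as $t^{-2+\gamma}$, where $\gamma$ is arbitrarily small for sufficiently small clouds, and the exponent 2 is optimal.

---

The motion of a massless particle of charge $q$ is governed by Ori's form [1] of the Lorentz force law,
$$k^\mu\nabla_\mu k^\alpha=qF^\alpha{}_\beta k^\beta. \tag{1}$$
Unlike the geodesic equation, (1) allows the momentum $k$ to vanish at a finite event, where the particle bounces. Mann and Sajko [2] found that test particles obeying (1) in a Kerr–Newman spacetime have a surface of infinite blueshift. Without rotation it lies at $r=qQ/E$ for particles of energy $E$. They left open what this implies for the stability of a spacetime containing such particles.

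Bouncing charged null matter has since been used by Kehle and Unger [3] to form extremal black holes, and its bounce surfaces have been studied by Bick [4]. Vanishing momenta remain an obstacle to stability proofs. In flat spacetime Bigorgne [5] proved decay for data that avoid small momenta, and showed that classical solutions can otherwise fail to exist. For *neutral* null particles, a test gas decays on non-extremal Reissner–Nordström spacetimes [6], and Velozo Ruiz [7] proved the nonlinear stability of Schwarzschild in spherical symmetry. Angelopoulos, Kehle and Unger [8] recently described the spherical problem with $q\ne0$ as completely open, even away from extremality.

We solve the non-extremal problem here, with the full gravitational and electromagnetic back-reaction included. The infinite blueshift survives, but the black hole is stable. The proof rests on a deviation equation in which the mutual repulsion of the particles has a favourable sign. The use of geodesic deviation to avoid derivatives of the matter is due to Rein and Rendall [9], and the conversion of spreading into decay to Bardos and Degond [10]. As in the neutral case [6,7], we also use the instability of circular orbits. The main new difficulties arise when the hole attracts the particles. They can then return from arbitrarily far away, and the circular orbit recedes to infinity as the angular momentum decreases to $|qQ|$.

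We take the metric in the horizon-penetrating form
$$ds^2=-D(Ndt+dr)^2+2(Ndt+dr)\,dr+r^2d\Omega^2,\qquad D=1-2Mx+Q^2x^2,\qquad x=1/r. \tag{2}$$
Here $N,M,Q$ depend on $(t,r)$, and the electric field is $Q/r^2$. Beyond the matter they equal $1,M_0,Q_0$. We work in $t\ge0$, $r\ge M_0$. The inner boundary lies inside the hole, where $D<0$, so it absorbs particles and needs no boundary condition. Put $h=2-D$, $b=qQ$, $b_0=qQ_0$ and
$$K=N^{-1}\partial_t,\qquad L=hK+D\partial_r,\qquad \underline L=K-\partial_r .$$
The vectors $L,\underline L$ are null, and observers along $K$ generalize the static ones. For a particle with $p=k_r$ and angular momentum $\ell$, define
$$e=\sqrt{p^2+h\ell^2x^2},\qquad \omega=-g(k,\underline L)=\frac{e+p}{h},\qquad \nu=-g(k,L)=e-p. \tag{3}$$
Then $\omega\nu=\ell^2x^2$, $k^t=e/N$ and $k^r=\omega-e$. We also write $\Pi=-g(k,K)=\omega-p$ and $E=\Pi+bx$.

The distribution function $f(t,r,p,\ell)$ is constant along (1):
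$$f_t+H_pf_r-H_rf_p=0,\qquad H=N\Pi+\int_r^\infty Nbx^2\,dr. \tag{4}$$
Write $\langle X\rangle=\int Xf\,e^{-1}dp\,\ell d\ell$. The stress tensor of the gas is $\langle k^\mu k^\nu\rangle/4\pi r^2$, and $n=\langle e\rangle$ is the number of particles per unit $r$. The Einstein–Maxwell equations reduce to
$$\partial_rQ=qn,\qquad \partial_rM=\langle eE\rangle,\qquad \partial_r\log N=x\langle\omega^2\rangle. \tag{5}$$
Indeed, (4) and (5) give $KQ=-q\langle k^r\rangle$ and $\partial_r[N^2(KM+\langle k^rE\rangle)]=0$, so that $KM=-\langle k^rE\rangle$. The angular equation then follows from the Bianchi identity.

By a solution we mean an $f$ that is $C^1$ in $(t,r,p)$ for each $\ell>0$ and, on bounded time intervals, has bounded support and first derivatives bounded uniformly in $\ell$. The stress tensor is then $C^1$.

Our result is the following. *Fix $0<|Q_0|<M_0$, $q\neq0$, $0<\gamma<1/4$, and a compact set of $(r,p,\ell)$ on which $M_0\le r\le R$. The set may contain $p=\ell=0$. Let $f_0$ be smooth and supported in it, with $0\le f_0\le\epsilon$. For sufficiently small $\epsilon$:*

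*(i) There is a unique solution for all $t\ge0$. Its momenta are uniformly bounded, and*
$$|M-M_0|+|Q-Q_0|+r|N-1|+n\le C\epsilon. \tag{6}$$

*(ii) Let $\phi_j=\exp(-ct)$ if $b_0>0$, and $\phi_j=(1+t)^{-j+\gamma}$ if $b_0<0$. There are constants $M_\infty,Q_\infty$ such that*
$$n\le C\epsilon\,\phi_2\qquad(r\le R), \tag{7}$$
$$|M-M_\infty|+|Q-Q_\infty|+|N(t,r)-N(t,M_0)|\le C\epsilon\,\phi_1\qquad(r\le R+t/2). \tag{8}$$

*(iii) If $b_0<0$ and $f_0\ge\epsilon/2$ on a certain box in phase space, described below, then*
$$|Q(t,M_0)-Q_\infty|\ge c\epsilon(1+t)^{-1-\gamma}. \tag{9}$$

Here and below $C,c>0$ are independent of $\epsilon$, of time and of the particle. The components of the stress tensor of the gas are at most $Cn/r^2$. Thus (ii) says that the exterior settles down to a Reissner–Nordström solution. Since $|\partial_tQ|\le|q|n$, (iii) excludes any power faster than $t^{-2-\gamma}$ in (7).

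We begin with the equations of motion. Let
$$\kappa=Mx-Q^2x^2-\tfrac12\langle\omega\nu\rangle,$$
and define the connection form of the $(t,r)$ metric by $\nabla\underline L=\Gamma\otimes\underline L$. The field equations give $\Gamma(\underline L)=-x\langle\omega^2\rangle$ and $\Gamma(L)=-\Box r=-2\kappa x$, where $\Box$ is two-dimensional. They also show that this metric has Gauss curvature
$$x^2\left(2\kappa-Q^2x^2-\langle\omega\nu\rangle\right). \tag{10}$$
With $d/d\lambda=k^\mu\nabla_\mu$, equation (1) reads
$$\frac{d\omega}{d\lambda}=\omega\left[\Gamma(k)+bx^2+x\nu\right],\qquad \frac{d\nu}{d\lambda}=-\nu\left[\Gamma(k)+bx^2+Dx\omega\right]. \tag{11}$$

Let a dot denote $d/d\tau=r^2d/d\lambda$, and put
$$A=r\omega,\quad B=r\nu,\quad \alpha=DA,\quad u=\frac{\dot r}{r}=\frac{\alpha-B}2,\quad z=r\Pi=\frac{\alpha+B}2 .$$
Then $AB=\ell^2$ and $z^2=u^2+D\ell^2$. Along a trajectory the field equations give
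$$\dot D=2\kappa u+\tfrac12\left(DB\langle\omega^2\rangle-A\langle\nu^2\rangle\right),\qquad \dot b=\tfrac12q^2r\left(A\langle\nu\rangle-B\langle\omega\rangle\right). \tag{12}$$
Combining (11) and (12), we obtain the exact equations
$$\dot\omega=-r\kappa\,\omega^2+b\omega+\ell^2x\left(1-\tfrac12\langle\omega^2\rangle\right), \tag{13}$$
$$\dot B=-\tfrac12\left(1-\langle\omega^2\rangle\right)B^2-bB-\left(\tfrac12D-\kappa\right)\ell^2, \tag{14}$$
$$\dot\alpha=\tfrac12\alpha^2+b\alpha+\left(\tfrac12D-\kappa\right)\ell^2-\tfrac12A^2\langle\nu^2\rangle, \tag{15}$$
$$\dot u=z(z+b)-\kappa\ell^2-\tfrac14\left(B^2\langle\omega^2\rangle+A^2\langle\nu^2\rangle\right). \tag{16}$$

These equations bound the momenta. Suppose that $\omega,B\le P$ on the support of $f$. The total number of particles is at most $C\epsilon$, so (5) gives (6). Also $dp/e=d\omega/\omega$ and $\ell^2x/P\le\omega\le P$, whence
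$$\langle\omega\rangle+\langle\omega^2\rangle+r\langle\nu\rangle+r^2\langle\nu^2\rangle+r\langle\omega\nu\rangle\le C\epsilon. \tag{17}$$
For small $\epsilon$ we have $r\kappa\ge\frac12(M_0-Q_0^2/M_0)>0$. If $P$ was chosen large before $\epsilon$ was chosen small, (13) is negative for $\omega\ge P/2$ and (14) is negative for $B\ge P/2$. By continuity, $\omega,B\le P/2$ as long as the solution exists. Note also that $h\ge1$, $N\le1$ and $|dr/dt|\le1$.

We next establish existence, allowing constants to depend on the time interval for this purpose only. The derivative of $H$ that becomes singular at zero momentum is $H_{pp}=N\ell^2x^2/e^3$. Nevertheless,
$$\int H_{pp}\,dt\le C\quad\text{uniformly in }\ell. \tag{18}$$
To see this, note that $H_{pp}$ is bounded unless $p$ and $\ell$ are both small. In that case $dp/dt=Nbx^2+O(e)$ has a fixed sign and is bounded away from zero. The strip of small $p$ is therefore crossed at most once, and it contributes at most $C\int\ell^2(p^2+\ell^2)^{-3/2}dp\le C$.

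Now solve (5) and (4) alternately. For a short time the iterates retain $h\ge1$, $Q\ne0$ and $D(t,M_0)<0$. The coefficient $H_{rp}$ is bounded, and $H_{rr}$ is at most linear in the first derivatives $\partial f$. By (18), $\partial f$ stays bounded for a time depending on its initial bound.

Moreover, $|H_{ppr}|+\ell|H_{ppp}|\le CH_{pp}$, while $\partial^2f$ enters $H_{rrr}$ linearly and only through integrals against $dp\,\ell d\ell$. Gronwall's inequality therefore bounds $\ell\,\partial^2f$ as long as $\partial f$ is bounded. Since $H_r$ and $H_p$ are Lipschitz functionals of $f$ in the supremum norm, the transport equation for differences shows that the iterates converge uniformly and that solutions are unique. The bound on $\ell\,\partial^2f$ makes the limit $C^1$.

To continue the solution we must bound $\partial f$. Following [9], divide (11) by $k^t$, vary it at fixed $t$, and use the variables
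$$\delta r,\qquad \delta\omega-\omega\Gamma(\partial_r)\delta r,\qquad \delta\nu+\nu\Gamma(\partial_r)\delta r .$$
Their combined size is comparable to $|\delta r|+|\delta p|$. In their linear equations, derivatives of $\Gamma$ occur only through $d\Gamma$, which is bounded by (10). The remaining coefficients are at most $C(1+H_{pp})$. By (18), $\partial f$ cannot blow up in finite time. This proves (i).

Decay will come from the spreading of trajectories. Multiply the $(t,r)$ metric by $x^2$. By (10) and $\Box r=2\kappa x$, its curvature becomes $6\kappa-1$. A trajectory becomes a timelike curve with proper time $\ell\tau$ and outward acceleration $b/\ell$. For a family with fixed $\ell$, compared at equal $t$, the quantity $Y=e\,\delta r$ is $\ell$ times the normal displacement. The deviation equation for curves of prescribed acceleration is
$$\ddot Y=WY,\qquad W=W_0+\tfrac12q^2r\left(A\langle\nu\rangle+B\langle\omega\rangle\right),\qquad W_0=b^2+\ell^2(6\kappa-1). \tag{19}$$
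The term added to $W_0$ comes from the normal derivative of $b$, and it is nonnegative. Thus $W$ has the lower bound $W_0$, which does not depend on $p$.

This gives an ordering principle. *Follow a family backwards from a time at which, for every member, $Y\ge0$ and $Y$ has positive backward derivative. As long as $W_0\ge0$ between the two extreme members, they do not meet at an earlier time.* Indeed, while $Y>0$ throughout the family, the family is ordered in $r$ and lies between its extremes. There (19) keeps $Y$ positive and increasing.

Let $y$ solve (19) with $y=0$, $\dot y=1$ at $t=0$. Where $\delta r=0$ we have $\dot Y=\ell^2\delta p/e$. Constancy of the Wronskian then shows that trajectories ending at a fixed event $(t,r)$ satisfy
$$\left|\frac{\partial r(0)}{\partial p(t)}\right|=\frac{\ell^2|y(t)|}{e(0)\,e(t)}. \tag{20}$$
Let $J$ be a set of momenta in the support of $f(t,r,\cdot,\ell)$. Suppose that $A\le C$ on $J$, and that $W_0\ge0$ on and between its trajectories. The map $p\mapsto r(0)\in[M_0,R]$ is then injective on $J$. Using (20) and $|p|\le e\le Cx$, we find for $0<\theta<1$ that
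$$|J|\le\frac{Cx}{1+\ell^2\inf_Jy}\le Cx\,\ell^{-2+2\theta}\left(1+\inf\nolimits_Jy\right)^{-1+\theta}. \tag{21}$$

We now choose $\theta\le1/100$ small in terms of $\gamma$, then a large radius $R_*>R$, then a small $\eta>0$, and finally $\epsilon$. Since $r\kappa\ge c$, we can arrange that
$$W_0\ge c\qquad\text{for }\ell\le|b_0|+\eta,\quad r\le2R_*. \tag{22}$$

Say that a particle has *escaped* once $r\ge R_*$ and $u\ge2|b_0|$. For $r\ge R_*$, (16) gives $\dot u\ge z[(1-C\epsilon)z+b-Cx]$. Hence
$$\dot u\ge cz(1+z) \tag{23}$$
after escape. For $u\ge0$ this implies $du\ge c\,d\log r$ and $dt\le Cr\,du$. Starting from radius $r_1$, the particle therefore reaches any fixed value of $u$ within a time $Cr_1$.

Put $v=\sqrt{32/33}$ and $\mathcal Z=\{r\le R_*+vt\}$. The speed is $dr/dt=Nu/[z+(1-D)A]$, which tends to 1 as $u,r\to\infty$. It follows that *a particle escaping at time $t_1$ lies outside $\mathcal Z$ for $t\ge C(1+t_1)$.* Before escape $A$ is bounded. If also $\ell\ge|b_0|/2$, the particle is then inside $\mathcal Z$, because $u/z\le v$ for $r\ge R_*$.

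If $b_0>0$, or if $\ell\ge|b_0|+\eta$, then (23) holds for all $u$ beyond some radius $R_1\ge R_*$. We may take $R_1=R_*$ when $b_0>0$. A particle of either kind that reaches $R_1$ never returns, and it escapes within a bounded time. We claim that *these particles contribute at most $C\epsilon\exp(-ct)$ to $n$ in $r\le R_1$.* For $b_0>0$ and $\ell\le b_0+\eta$ this follows from (21) and (22), since $\tau\ge ct$.

For $\ell\ge|b_0|+\eta$, the trajectories concerned stay in a compact subset $\mathcal K$ of phase space. Consider first $\epsilon=0$. Then $E$ is conserved and $\dot x$ solves (19). Turning points occur where $E=V(x)\equiv b_0x+\ell x\sqrt D$. We have $V'(0)>0$ and
$$V''=-\frac{\ell\left[2\kappa D+(M_0^2-Q_0^2)x^2\right]}{xD^{3/2}}<0. \tag{24}$$
There is thus exactly one circular orbit $x_c(\ell)$, and every other orbit turns at most once. At $x_c$ we have $W_0=-\ell x\sqrt D\,V''>0$. Fix an open strip about $x_c(\ell)$ in which $W_0\ge c$.

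Only the circular orbits stay in $\mathcal K$ for all time. Let $\mathcal U$ be the compact set of points whose past orbits stay in $\mathcal K$. Those orbits are circular, or approach a circular one without turning. Along each, take the solution of (19) that starts from zero with unit backward derivative. This solution and its backward derivative tend to $+\infty$. For a circular orbit this is clear. For the others it follows by Sturm comparison with the nonvanishing, decaying solution $\dot x$.

By compactness there is a $T_1$ such that, after backward time $T_1$, all these orbits remain in the strip and both quantities exceed 1. By (6) and (17), the equations of motion and $W$ change by only $O(\epsilon)$ on compact sets. For some $d>0$ and small $\epsilon$, both quantities therefore exceed $1/2$ after backward time $T_1$ on every true trajectory ending within $2d$ of $\mathcal U$.

There is also a $T_2\ge T_1$ with the following property for small $\epsilon$. A trajectory staying in $\mathcal K$ during $[0,t]$, with $t\ge3T_2$, ends within $d$ of $\mathcal U$ and lies in the strip during $[T_2,t-T_1]$. Otherwise a limit with $\epsilon\to0$ and $T_2\to\infty$ would contradict the properties just listed.

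At a given $(t,r,\ell)$, cut the range of $p$ into boundedly many intervals of length $d$. On the part of each in the support of $f$, the ordering principle, applied from time $t-T_1$, makes $p\mapsto r(T_2)$ injective. By (19) its derivative is at least $c\exp(ct)$ in magnitude. This proves the claim.

There remain the attracted particles with $\ell\le|b_0|+\eta$. We treat them by a continuity argument on an interval $[0,T]$, assuming the following bound on the oscillation of $b$:
$$\operatorname*{osc}_{\mathcal Z\cap\{s\le t\le T\}}b\le\sqrt\epsilon\,(1+s)^{-2/3}\qquad(0\le s\le T). \tag{25}$$
For small $T$ this follows from (6). Define
$$b_*=b(T,M_0),\quad w=b_*^2-\ell^2,\quad \mu=M_0\ell^2,\quad S^2=|w|+\mu x,\quad a=\alpha+b_*,\quad \rho=r\alpha .$$
Then $S^2\ge cx$, and $S\ge c$ when $\ell\le|b_0|/2$. For a particle in $r\ge R_*$ that has not escaped, (15), (17) and (19) give
$$\dot a=\tfrac12(a^2-w)-2\mu x+O(\mathcal R),\qquad 2\alpha(a-u)=a^2-w-2\mu x+O(\mathcal R), \tag{26}$$
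$$W_0=w+6\mu x+O(\mathcal R),\qquad \dot\rho/\rho=a+O(x+\mathcal R). \tag{27}$$
Here $\mathcal R=|b-b_*|+(\epsilon+x)x$, and the implied constants do not depend on $\theta$, $R_*$ or $\eta$.

Call a particle *slow* up to time $t$ if it has not escaped and has so far obeyed
$$a^2\le w+\theta^2|w|+5\mu x\qquad\text{whenever }r\ge2R_*. \tag{28}$$
In that region a slow particle has $|u|\le CS$. This is trivial unless $S$ is small, and then both $\alpha$ and $B=D\ell^2/\alpha$ equal $|b_*|+O(S)$. It follows that $dr/dt\le CS$. Estimating the time needed to pass from $r/2$ to $r$ gives
$$1+t\ge c\,r/S. \tag{29}$$
For $\ell\ge|b_0|/2$ the particle lies in $\mathcal Z$, so (25) yields $|b-b_*|\le C\sqrt\epsilon\,(xS)^{2/3}\le C\sqrt\epsilon\,S^2$. For smaller $\ell$ the last bound follows from (6). With our order of choices, every $O(\mathcal R)$ term is therefore at most $\theta^3S^2$.

We first show that *a particle which ceases to be slow at time $t_1$ never returns to $r\le R_*$, and escapes by the time $C(1+t_1)/\sqrt{|w|}$.* This statement concerns times up to $T$, and we may assume that the particle has not escaped at $t_1$.

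Denote values at $t_1$ by a subscript 1. At that instant (28) holds with the inequality reversed, so (26) gives $\dot a>0$ and $u<a$. If $a_1\le0$, both $r$ and $a^2-5\mu x$ would be strictly decreasing, and (28) would have failed earlier. Hence $a_1>0$. Until escape, and as long as $x\le1.1x_1$, the errors remain below $\theta^3S_1^2$. Therefore
$$\dot a\ge\tfrac12G,\qquad G=a^2-a_1^2+\tfrac12\theta^2S_1^2 . \tag{30}$$

The restriction on $x$ persists. If $w\ge0$, then $\alpha>\ell$ and $u>0$. If $w<0$, then $u\ge-C|w|$, and (30) makes $\alpha>\ell$ after an interval $\Delta\tau\le C\theta^{-2}$. In that interval $\log x$ increases by at most $C\theta^{-2}(\eta+\epsilon)$, which is small.

By (30), escape occurs within $\Delta\tau\le C/S_1$. Since $\dot G/G\ge a$, (27) gives $(\log\rho-\log G)^{\displaystyle\cdot}\le CS_1^2$. Consequently
$$\dot t\le C\rho\le Cr_1G/S_1^2\le Cr_1\dot a/S_1^2 .$$
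As $a$ is bounded before escape, the elapsed time is at most $Cr_1/S_1^2$. By (29) this is at most $C(1+t_1)/\sqrt{|w|}$, as claimed.

We next show that slow trajectories spread. If $w<0$, (28) forces $|w|\le5.1\mu x$. For either sign of $w$, (27) then gives $W_0\ge S^2/8$ on a slow trajectory in $r\ge2R_*$. Moreover, $W_0>0$ at all smaller radii at the same time. This follows from (22) and from the bound $W_0\ge b^2-\ell^2+(6-\theta^3)\mu x$ for $r\ge2R_*$, whose right side decreases with $r$ because $b<0\le\partial_rb$. Thus (21) applies to slow particles.

For $\zeta=\pm(1-\theta)a$, equations (26)–(28) give
$$W-\dot\zeta-\zeta^2\ge(2\theta-\theta^2)w-\tfrac32\theta^2|w|+\tfrac12\mu x-2\theta^3S^2\ge0. \tag{31}$$
We also have $\dot\zeta+\zeta^2\le W$ for $\zeta=c_1S$, because $|\dot S|\le CS^2$. The small constant $c_1$ is independent of $R_*$.

Consider an excursion into $r\ge2R_*$. Let $y_0$ solve (19) with $y_0=0$, $\dot y_0=1$ at its start. Then $y\ge y_0$, since $W\ge0$ along the whole trajectory. The ratio $\xi=\dot y_0/y_0$ solves $\dot\xi+\xi^2=W$ and starts from $+\infty$, so it dominates each of the three functions $\zeta$. For large $R_*$, (27) now gives
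$$|\dot\rho/\rho|\le(1+3\theta)\,\dot y_0/y_0. \tag{32}$$

We have $\rho\le C$ during the first unit of $\tau$, after which $y_0\ge1$. We also have $\rho\le C$ on any return to $2R_*$. Integrating (32) shows that $\rho\le C(1+y(t))^{(1+3\theta)/j}$ on every excursion before time $t$. Here $j=1$ in general, and $j=2$ if $r(t)\le2R_*$, since the return journey then counts as well.

Since $W\ge c|w|$, the total parameter length obeys $\sqrt{|w|}\,\tau\le C\log(2+y)$. Also $Ndt+dr=r^2\omega\,d\tau$, where $r^2\omega$ equals $\rho/D$ on the excursions and is bounded elsewhere. Hence $\sqrt{|w|}\,t\le C(1+y)^{(1+4\theta)/j}$. By (21), the momenta of slow particles at $(t,r,\ell)$ have measure
$$|J|\le Cx\,\ell^{-2+2\theta}\left(\sqrt{|w|}\,t\right)^{-j\sigma},\qquad \sigma=\frac{1-\theta}{1+4\theta}<1. \tag{33}$$
The singularities at $\ell=0$ and at the threshold $\ell=|b_*|$ are both integrable against $\ell\,d\ell$. Every particle of this class in $r\le R$ is slow, so the class contributes at most $C\epsilon t^{-2\sigma}$ to $n$ there.

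A particle that has neither escaped nor been absorbed at time $s$ was slow at time $t=c\sqrt{|w|}\,s$, provided $\sqrt{|w|}\,s\ge C$. Integrate (33), with $j=1$, over $r\le R+s$. At fixed $\ell$ such particles occupy a phase volume of at most
$$C\ell^{-2+2\theta}(|w|s)^{-\sigma}\log(2+s).$$
When $\sqrt{|w|}\,s\le C$, this bound follows simply from conservation of phase volume. Their total number is therefore at most $C\epsilon s^{-\sigma}\log(2+s)$.

We can now close the argument. A particle that visits $\mathcal Z$ between a large time $s$ and $T$ had neither escaped nor been absorbed at time $s/C$. Adding all classes, and taking $\theta$ small enough, we find that there are at most $C\epsilon\phi_1(s)$ such particles.

The value of $b$ at an event is $b_0$ minus $q^2$ times the number of particles outside it. The left side of (25) is thus at most $C\epsilon\phi_1(s)$. For small $\epsilon$ this strictly improves (25), which therefore holds for every $T$. For $b_0>0$ the count holds without any such assumption. This proves (7). The same count, inserted in (5) and in the equations for $KQ$ and $KM$ at $r=M_0$, proves (8).

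To prove (iii), take $\ell$ near $|b_0|/2$. For $\epsilon=0$, the potential $V$ is then negative and decreasing in $x$. There is no circular orbit, and every turning point is a maximum of $r$. Choose a box with these values of $\ell$, with $r$ in a short interval outside the horizon, and with $p_-\le p\le p_+$. Here $p_-$ gives $E<0$, while $p_+$ gives outgoing motion with $E>0$.

For small $\epsilon$, the particle with $p_-$ is absorbed in bounded time and the one with $p_+$ escapes. At fixed initial $r,\ell$, the absorption time $t_a(p)$ is therefore $C^1$ on a maximal interval $[p_-,p_*)$, and it diverges at $p_*$. Comparison with $\epsilon=0$ shows that a long-lived trajectory of this family makes one excursion beyond $2R_*$, preceded and followed by bounded intervals of $t$ and $\tau$.

On the excursion the particle is slow, and $w$ is near $3b_0^2/4$. For large $R_*$, (12), (17), (19) and (26) give
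$$\dot a=\tfrac12(a^2-w)+O(\theta^3),\qquad W+\dot b=w+O(\theta^3). \tag{34}$$
By the first equation, $a$ crosses the range $|a|\le\sqrt w-\theta$ at most once, downwards, in bounded $\tau$. Since $\rho$ is bounded above and below at both ends of the excursion, (27) gives
$$t_a\ge c\max\rho\ge c\exp\left[\tfrac12(\sqrt w-2\theta)\tau\right].$$

By the second equation, $\xi=\dot y/y$ satisfies $\dot\xi+\dot b=w-\xi^2+O(\theta^3)$. Since $b$ varies by only $O(\epsilon)$, we have $\xi\le\sqrt w+2\theta$ after a bounded interval. Hence $y\le C\exp[(\sqrt w+2\theta)\tau]\le Ct_a^{2+\gamma}$ for small $\theta$.

Formula (20) holds equally with the two times exchanged, and $r=M_0$ is crossed transversally. Therefore $|dt_a/dp|\le Ct_a^{2+\gamma}$, which integrates to $t_a^{-1-\gamma}\le C(p_*-p)$. At least $c\epsilon(1+t)^{-1-\gamma}$ particles are thus absorbed after time $t$. This is (9).

Finally, we return to the blueshift, taking $b_0>0$. An observer along $K$ measures the frequency $\Pi/\sqrt D$. For an outgoing radial particle, (15) becomes
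$$\frac{d\Pi}{dr}=\frac b{r^2}-\frac{\langle\nu^2\rangle}{rD^2}\,\Pi. \tag{35}$$
Fix an emission radius $r_e$ outside the unperturbed horizon, and take $\epsilon$ small. Let the emitted frequency tend to zero, at any emission time. By (6) and (17), the frequency at infinity tends to
$$E=\left(1+O(\epsilon)\right)qQ_0/r_e. \tag{36}$$
The infinite blueshift of [2] therefore persists under back-reaction, with only a small displacement of its surface.

For any particle, however, $\Pi/\sqrt D\ge\sqrt{\omega\nu}=\ell/r$, and the frequencies of the gas at infinity are bounded. A blueshift by a factor $Z$ between $r\le R$ and infinity thus requires $\ell\le C/Z$. At most $C\epsilon Z^{-2}$ particles satisfy this.

In summary, charged null particles are infinitely blueshifted in the self-gravitating problem as they are in the test-particle one. The effect produces no large energies, and small spherical clouds leave behind a nearby Reissner–Nordström black hole. The slow relaxation comes instead from attracted particles of nearly zero energy, which return from large distances. We have not removed the loss $\gamma$ in the exponents, and the allowed size of the cloud depends on $\gamma$. The argument uses $0<|Q_0|<M_0$ and spherical symmetry, so it does not settle the extremal or rotating cases.

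**References**

[1] A. Ori, Class. Quantum Grav. **8**, 1559 (1991).

[2] R. B. Mann and W. N. Sajko, *Infinite Blueshift of Charged Null Particles*, preprint WATPHYS TH-94/05 (1994).

[3] C. Kehle and R. Unger, *Extremal black hole formation as a critical phenomenon*, arXiv:2402.10190.

[4] D. Bick, *Timelike bounce hypersurfaces in charged null dust collapse*, arXiv:2602.15786.

[5] L. Bigorgne, arXiv:1712.09698 and arXiv:1812.09716.

[6] L. Bigorgne, *Decay estimates for the massless Vlasov equation on Schwarzschild spacetimes*, Ann. Henri Poincaré (2023); M. Weissenbacher, *Decay and non-decay for the massless Vlasov equation on subextremal and extremal Reissner–Nordström black holes*, Arch. Ration. Mech. Anal. (2024).

[7] R. Velozo Ruiz, Ph.D. thesis, University of Cambridge (2023).

[8] Y. Angelopoulos, C. Kehle and R. Unger, *The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold*, arXiv:2603.10378, Sec. 1.2.4.2.

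[9] G. Rein and A. D. Rendall, Commun. Math. Phys. **150**, 561 (1992).

[10] C. Bardos and P. Degond, Ann. Inst. H. Poincaré Anal. Non Linéaire **2**, 101 (1985).
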